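\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb R^{2\times2}}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Irregular stationary points]{Irregular stationary points of polyconvex functionals in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Evans's partial regularity theorem does not extend from minimizers to stationary points, already for maps $\R^2\to\R^2$. For every large $p$ there is a smooth, strongly polyconvex integrand of growth $p$ whose stationary points in $W^{1,p}$ satisfy an $h$-principle and can have an unbounded gradient in every open set. For an integrand which blows up at the boundary of its domain, we obtain bi-Lipschitz solutions which are nowhere $C^1$.
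\end{abstract}

\maketitle

\section{Introduction}

Since the work of Evans \cite{Ev} it has been known that minimizers of
$$
\mathbb E(u)=\int_\Omega F(Du)\,dx
$$
are smooth on an open set of full measure, if $F$ is smooth, strongly quasiconvex and of controlled polynomial growth. We consider maps $u:\Omega\to\R^2$ on a bounded open set $\Omega\subset\R^2$, and integrands which are \emph{strongly polyconvex}: $F-\eps|X|^2$ is a convex function of $(X,\det X)$ for some $\eps>0$. Outer and inner variations show that a minimizer solves
\begin{equation}\label{e:stat}
\Div DF(Du)=0,\qquad \Div\bigl(Du^TDF(Du)-F(Du)I\bigr)=0.
\end{equation}
We call $u\in W^{1,1}$ \emph{stationary} if $F(Du)$ and the two matrix fields in \eqref{e:stat} are integrable and \eqref{e:stat} holds in distributions.

The first equation alone gives no partial regularity. M\"uller and \v Sver\'ak \cite{MS} for quasiconvex $F$, and Sz\'ekelyhidi \cite{Sz} for polyconvex $F$, constructed Lipschitz solutions which are nowhere $C^1$. It has remained open whether the second equation restores partial regularity; see \cite{DDKT} and the overview in \cite[Section 1.1]{GT1}. The known results mostly point towards regularity. De Lellis, De Philippis, Kirchheim and Tione \cite{DDKT} proved that the $T_N$ configurations behind \cite{MS,Sz} do not exist for \eqref{e:stat}; see also \cite{HT}. Regularity theorems hold for integrands close to the area \cite{DT,Ti} and for conformally invariant, frame indifferent integrands in the plane \cite{GT1}. In the other direction, compactness is known to fail for targets of high dimension (see \cite{GT1}), and a minimizer $\R^2\to\R^6$ with one singular point was found in \cite{GT2}.

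In this paper we answer the question in the negative, in the energy space and in the lowest possible dimensions.

\begin{theorem}\label{t:main}
There is $p_0$ such that for every $p\ge p_0$ there exists $F\in C^\infty(\M)$ with
\begin{equation}\label{e:growth}
\begin{gathered}
F(X)-(1+|X|^2)^{p/2}\ \text{ nonnegative and polyconvex},\\
|D^2F(X)|\le C(1+|X|^{p-2}),
\end{gathered}
\end{equation}
and with the following property. For every bounded open $\Omega\subset\R^2$ and every Lipschitz map $u_0:\overline\Omega\to\R^2$ there is $e_0$ such that, for all $e>e_0$ and $\sigma>0$, there is a stationary map $u\in W^{1,p}(\Omega;\R^2)\cap C(\overline\Omega;\R^2)$ with
\begin{enumerate}[(i)]
\item $u=u_0$ on $\partial\Omega$ and $|u-u_0|<\sigma$ in $\Omega$;
\item $\mathbb E(u)=e|\Omega|$;
\item $Du$ essentially unbounded on every nonempty open subset of $\Omega$.
\end{enumerate}
If $u_0$ is affine, one can take $e_0=F(Du_0)$.
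\end{theorem}

By \eqref{e:growth}, $F$ satisfies the hypotheses of \cite{Ev}. Letting $\sigma\to0$, we see that every Lipschitz map is a weak $W^{1,p}$ limit of stationary maps. Taking $u_0$ affine and $e\downarrow F(Du_0)$, we obtain nowhere regular stationary maps with $\|Du-Du_0\|_{L^p}$ arbitrarily small. Thus compactness and $\eps$-regularity both fail.

The gradient can be given any integrability short of $L^\infty$, if $F$ is allowed to grow faster.

\begin{theorem}\label{t:orlicz}
For every smooth convex $\Psi:\M\to[0,\infty)$ there is a smooth $F$, with $F-\Psi$ nonnegative and polyconvex, for which the conclusions of Theorem \ref{t:main} hold with $W^{1,1}$ in place of $W^{1,p}$. In particular $\Psi(Du)\in L^1$.
\end{theorem}

The gradient can also be kept bounded, if $F$ takes the value $+\infty$, as stored energies in elasticity do.

\begin{theorem}\label{t:lip}
For every $\eps\in(0,1)$ there is a continuous, strongly polyconvex $F:\M\to(0,\infty]$ with the following properties. The set $\mathcal D=\{F<\infty\}$ satisfies $I\in\mathcal D\subset B_\eps(I)$, and $F$ is smooth in $\mathcal D$. For every bounded open $\Omega$ there are infinitely many stationary bi-Lipschitz homeomorphisms of $\overline\Omega$ which equal the identity on $\partial\Omega$ and are not $C^1$ on any open set.
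\end{theorem}

All our solutions are built from arbitrarily large stresses. For this reason we do not decide the case of Lipschitz maps and finite-valued $F$, which is the setting of \cite{DDKT}, nor the case of quadratic growth.

The integrands penalize the crossing of twelve cones $\det(X-A_k)=0$. Just beyond such a cone the stress is large and almost of rank one. We place the cones so that any error in \eqref{e:stat} can be concentrated on a small set and matched there by these stresses. The remaining error is smaller in $L^1$ and is passed on to a stiffer copy of the penalty. The construction never returns to an earlier stage, so the obstruction of \cite{DDKT} does not apply. Concentration on small sets is in the spirit of the staircase laminates of \cite{Fa,CFM}, and the use of an energy gap to control the error follows \cite{DS}.

\section{The reformulation as a differential inclusion}

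We use the div--curl formulation of \cite[Section 2]{DDKT}. Let $J$ be the rotation by $\pi/2$ and $n^\perp=Jn$. We write $X:Y=\tr X^TY$ and $|X|^2=X:X$. A \emph{stress} is a pair $W=(Y,Z)$ of $2\times2$ matrices, with norm $|W|=|Y|+|Z|$. A \emph{state} is a pair $(X,W)$ with $X\in\M$. Set
$$
T_F(X)=\bigl(DF(X),\ X^TDF(X)-F(X)I\bigr).
$$
Then \eqref{e:stat} says that $W=T_F(Du)$ is divergence-free.

Identify a state with the $6\times2$ matrix with blocks $X$, $YJ$, $ZJ$. The gradient of a Lipschitz map $U:\Omega\to\R^6$ then corresponds to a pair $(Du,W)$ with $\Div W=0$, which we call a \emph{subsolution}. The matrices of rank at most one correspond to the wave cone
$$
\Lambda=\{(a\otimes n,\ b\otimes n^\perp,\ z\otimes n^\perp):a,b,z,n\in\R^2\}.
$$
The function
$$
\gamma(X,W)=\tfrac12(X:Y-\tr Z)
$$
is linear in $W$, and it is a linear combination of minors of the $6\times2$ matrix. In particular it is affine along $\Lambda$. Since $\gamma(X,T_F(X))=F(X)$, the \emph{defect} $D$ and the \emph{gap} $g$ of a state satisfy
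$$
D:=W-T_F(X),\qquad g:=\gamma(X,W)-F(X)=\gamma(X,D).
$$
For a state $(X',W')$ we write $D'$ and $g'$.

A \emph{laminate of finite order} is a probability measure obtained from a Dirac mass by finitely many splittings. Each splitting replaces an atom by two atoms whose difference is in $\Lambda$, keeping the mass and the barycenter. A Lipschitz map is \emph{piecewise affine} if it is affine on each of countably many disjoint open sets which cover its domain up to a null set. The one external result which we use is the following.

\begin{lemma}[{\cite[Lemma 3.2]{MS}}]\label{l:MS}
Let $\sum\theta_i\delta_{S_i}$ be a laminate of finite order in $\R^{6\times2}$ with distinct atoms and barycenter $S$, and let $Q$ be an open square. For every small $\eps>0$ there is a piecewise affine $U:Q\to\R^6$ with $U=Sx$ on $\partial Q$, $|U-Sx|<\eps$, and $|\{|DU-S_i|<\eps\}|=\theta_i|Q|$ for all $i$.
\end{lemma}

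Let $F:\M\to[0,\infty]$ be continuous, and $C^1$ in $\mathcal D=\{F<\infty\}$. Let $\U_j$, $j\ge1$, be bounded open sets of states with $X\in\mathcal D$, and let $r_j>0$.

\medskip
\noindent{\bf Reduction Property (R).} There is a constant $C$ such that every state in $\U_j$ satisfies $g>0$ and $|D|\le C2^jg$, and is the barycenter of a laminate of finite order $\nu$ supported in $\U_{j+1}$ with
\begin{itemize}
\item $\int g'\,d\nu<g/4$;
\item $\int\bigl(|X'-X|+|W'-W|+|F(X')-F(X)|\bigr)\,d\nu<C2^jg$;
\item $|X'-X''|>r_j$ for some two atoms of $\nu$.
\end{itemize}

\begin{lemma}\label{l:iteration}
Assume (R). Let $(Du_*,W_*)$ be a piecewise affine subsolution with values a.e.\ in some $\U_{j_0}$, and let $\sigma>0$. Then there is a continuous stationary map $u$ with $u=u_*$ on $\partial\Omega$, $|u-u_*|<\sigma$ and
$$
\mathbb E(u)=\int_\Omega\gamma(Du_*,W_*)\,dx.
$$
It is a $W^{1,1}$ limit of Lipschitz maps belonging to subsolutions with values in the sets $\U_j$. On every nonempty open subset of $\Omega$, the essential range of $Du$ has diameter at least $\limsup r_j$.
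\end{lemma}

\begin{proof}
Starting from the given subsolution, we construct piecewise affine maps $U_j$, $j\ge j_0$, with $DU_j=(Du_j,W_j)\in\U_j$ a.e. Given $U_j$, exhaust its pieces up to null sets by disjoint open squares of diameter less than $2^{-j}$. In each square apply Lemma \ref{l:MS} to the laminate given by (R). Choose $\eps<2^{-j-1}\sigma$ so small that the new values lie in $\U_{j+1}$ and the three strict inequalities persist. Since $\U_{j+1}$ is bounded, the resulting map $U_{j+1}$ is Lipschitz.

The gaps $g_j$ satisfy $\int g_j\le C4^{-j}$. Hence $DU_j$ and $F(Du_j)$ are Cauchy sequences in $L^1$, the defects tend to $0$ in $L^1$, and $u_j\to u$ uniformly. Let $W=\lim W_j$, so that $\Div W=0$. Along a subsequence all these sequences converge a.e. Since $F(Du_j)$ has a finite limit and $F$ is continuous, $Du\in\mathcal D$ a.e. Therefore $F(Du_j)\to F(Du)$ in $L^1$ and $W=T_F(Du)$, so $u$ is stationary. The integral of $\gamma(DU_j)=F(Du_j)+g_j$ does not depend on $j$, because $\gamma$ is a combination of minors. This gives the value of $\mathbb E(u)$.

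Finally, a nonempty open set contains a square of stage $j$ for every large $j$. This square contains two pieces of $u_{j+1}$ whose gradients differ by more than $r_j$. Later stages do not change the mean of the gradient over a piece. So $Du$ has means over two subsets which differ by more than $r_j$.
\end{proof}

\section{Construction of the integrands}

Fix a smooth convex function $h$ with $h=0$ on $(-\infty,0]$ and $h'=1$ on $[1,\infty)$. Then $s-1\le h(s)\le s$ for $s\ge0$. Given matrices $A_1,\dots,A_{12}$, put
\begin{equation}\label{e:G}
q_k(X)=\det(X-A_k),\qquad G_{\delta,\eta}(X)=\eta\sum_{k=1}^{12}h\Bigl(\frac{-q_k(X)-\delta}{\eta}\Bigr).
\end{equation}
Each $q_k$ is affine in $(X,\det X)$. Hence $G_{\delta,\eta}$ is smooth, nonnegative and polyconvex. It vanishes where all $q_k\ge-\delta$.

\begin{proposition}\label{p:step}
There are matrices $A_1,\dots,A_{12}$, a compact set $\K\subset\M$ containing $0$, and constants $c,\rho\in(0,\frac12)$, $C,R\ge1$, $r_*>0$, such that all $q_k>0$ on $B_\rho$, $\K+B_1\subset B_R$, and the following holds. Let $0<\vartheta\le1$ and $0<\beta\le\delta\le c\vartheta$, and set
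$$
\eta=c^2\vartheta\beta,\qquad M=\frac1{c\vartheta\beta}.
$$
Then there is $\kappa\ge1$ such that, for every $F=F_0+\kappa G_{\delta,\eta}$ with $\|F_0\|_{C^2(B_R)}\le1$, every state with
$$
\dist(X,\K)<\rho,\qquad \min_kq_k(X)\ge-\delta+\beta,\qquad 0<g\le1,\qquad|D|\le Mg
$$
is the barycenter of a laminate of finite order $\nu$ with these properties:
\begin{enumerate}[(i)]
\item every atom has $X'\in B_R$, $0<g'<\kappa$ and $|D'|<\vartheta Mg'$;
\item every atom has $\min_kq_k(X')\ge-\delta-\beta$, and satisfies $|X'-X|<\beta$ or $\dist(X',\K)\le C\delta$;
\item $\int g'\,d\nu<g/4$ and $\int(|X'-X|+|W'-W|+|F(X')-F(X)|)\,d\nu\le CMg$;
\item $|X'-X''|>r_*$ for some two atoms.
\end{enumerate}
\end{proposition}

We prove this in Sections \ref{s:cones} and \ref{s:laminates}. To apply it we use a scaling. For $\lambda,E>0$, the substitution
\begin{equation}\label{e:scaling}
F\mapsto F(\lambda\,\cdot)/E,\qquad(X,Y,Z)\mapsto(X/\lambda,\ \lambda Y/E,\ Z/E)
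\end{equation}
preserves $\Lambda$, maps the graph of $T_F$ to the graph for the new integrand, and divides $\gamma$ and $g$ by $E$.

\medskip
\noindent{\bf Proof of Theorems \ref{t:main} and \ref{t:orlicz}, assuming Proposition \ref{p:step}.}

{\bf Step 1: The integrand.} Let $L=2R/\rho$, $\vartheta=1/L$ and $\beta=\delta=c\vartheta$. Let $\eta,M,\kappa$ be as in the proposition, and put $G=G_{\delta,\eta}$ and $\lambda_j=L^j$. Given $\Psi$, choose $E_j$ inductively so that
\begin{equation}\label{e:Ej}
\begin{gathered}
E_j\ge\lambda_j^2,\qquad E_{j+1}\ge\kappa E_j,\\
E_j\ge\Bigl\|\Psi(\lambda_j\,\cdot)+\kappa\sum_{i<j}E_iG(L^{j-i}\,\cdot)\Bigr\|_{C^2(B_R)},
\end{gathered}
\end{equation}
and set
$$
F(X)=\Psi(X)+\kappa\sum_{j\ge1}E_jG(X/\lambda_j).
$$
Since $G=0$ on $B_\rho$, the sum is locally finite. So $F$ is smooth, and $F-\Psi$ is nonnegative and polyconvex.

For Theorem \ref{t:main} take $\Psi=(1+|X|^2)^{p/2}$ and $E_j=E\lambda_j^p$. We have $|G|+|DG|+|D^2G|\le C(1+|X|^2)$, with $C$ independent of $p$. The norm in \eqref{e:Ej} is therefore at most
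$$
C_p\lambda_j^p+C\kappa E_j\sum_{m\ge1}L^{(4-p)m}.
$$
Thus \eqref{e:Ej} holds if $p\ge p_0$, for a suitable $p_0>4$, and $E$ is large. Moreover
$$
|D^2(F-\Psi)(X)|\le C_p\sum_{\rho\lambda_j\le|X|}\lambda_j^{p-4}|X|^2\le C_p|X|^{p-2},
$$
which proves \eqref{e:growth}.

{\bf Step 2: Property (R).} Write $D=(D_Y,D_Z)$ and let
$$
\U_j=\{|X|<\rho\lambda_j,\quad0<g<E_j,\quad\lambda_j|D_Y|+|D_Z|<Mg\}.
$$
On $B_{R\lambda_j}$ the terms of $F$ with index greater than $j$ vanish. So the scaling \eqref{e:scaling} with $(\lambda,E)=(\lambda_j,E_j)$ turns $F$ into $F_0+\kappa G$ on $B_R$, with $\|F_0\|_{C^2(B_R)}\le1$. Proposition \ref{p:step} applies to the rescaled states of $\U_j$. Scaling back, the atoms satisfy $|X'|<R\lambda_j<\rho\lambda_{j+1}$, $0<g'<\kappa E_j\le E_{j+1}$ and
$$
\lambda_{j+1}|D_Y'|+|D_Z'|\le L(\lambda_j|D_Y'|+|D_Z'|)<L\vartheta Mg'=Mg'.
$$
Hence they lie in $\U_{j+1}$. As $1\le\lambda_j\le E_j$, (iii) and (iv) give (R) with $r_j=r_*\lambda_j\to\infty$.

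{\bf Step 3: The initial subsolution.} Interpolating $u_0$ on a fine Whitney triangulation of $\Omega$, we obtain a piecewise affine $u_*$ with $u_*=u_0$ on $\partial\Omega$ and $|u_*-u_0|<\sigma/2$. Its gradient is bounded independently of $\sigma$. Take $W_*=(0,-eI)$, so that $\gamma=e$. For large $e$ we have
$$
e/2<g\le e,\qquad|D_Y|\le C,\qquad|D_Z|\le C+\sqrt2\,g.
$$
Let $j$ be the least index with $E_j>e$. Then $j\to\infty$ as $e\to\infty$, and $\lambda_j\le L\sqrt e$ by \eqref{e:Ej}. Since $M>2$, the subsolution takes values in $\U_j$ once $e$ is large.

If $u_0$ is affine and $g:=e-F(Du_0)>0$, take instead $u_*=u_0$ and $W_*=T_F(Du_0)-(0,gI)$. This state has $\gamma=e$ and lies in $\U_j$ for large $j$.

In both cases Lemma \ref{l:iteration}, with $\sigma/2$, gives the required map. In Theorem \ref{t:main} it belongs to $W^{1,p}$ because $F\ge|X|^p$.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{t:lip}, assuming Proposition \ref{p:step}.}
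Here the copies of the penalty accumulate at a finite distance. Fix $\beta_0>0$ with $3\beta_0\le c$ and $(3C+1)\beta_0<\rho$, and set
$$
\vartheta=1,\qquad\beta_j=2^{-j}\beta_0,\qquad\delta_j=3\beta_0-4\beta_j.
$$
Then $\beta_j\le\delta_j$ and $\delta_{j+1}=\delta_j+2\beta_j$. Let $\eta_j$, $\kappa_j$ and $M_j=2^j/(c\beta_0)$ be the corresponding constants, and let $G_j=G_{\delta_j,\eta_j}$. Put $\Psi=((R+1)^2-|X|^2)^{-1}$ in $B_{R+1}$ and $\Psi=\infty$ elsewhere. Choose
$$
E_j\ge2^j,\qquad E_{j+1}\ge\kappa_jE_j,\qquad E_j\ge\Bigl\|\Psi+\sum_{i<j}E_i\kappa_iG_i\Bigr\|_{C^2(B_R)},
$$
and let $F=\Psi+\sum_jE_j\kappa_jG_j$. This function is lower semicontinuous and strongly polyconvex. The sum is locally finite in
$$
\mathcal D=\{|X|<R+1,\ \min_kq_k>-3\beta_0\}.
$$
If some $q_k\le-3\beta_0$, then $G_j\ge4\beta_j-\eta_j\ge3\beta_j$ for all $j$, and the sum diverges. So $F=\infty$ outside $\mathcal D$, and $F$ is continuous.

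Let
$$
\U_j=\{\dist(X,\K)<\rho-2\beta_j,\ \min_kq_k>-\delta_j+\beta_j,\ 0<g<E_j,\ |D|<M_jg\}.
$$
In the open set $B_R\cap\{\min_kq_k>-\delta_{j+1}\}$ we have $F/E_j=F_0+\kappa_jG_j$, where $\|F_0\|_{C^2(B_R)}\le1$. Apply Proposition \ref{p:step} to this integrand and to a state of $\U_j$, with the stress divided by $E_j$. The atoms satisfy
$$
\min_kq_k(X')\ge-\delta_j-\beta_j>-\delta_{j+1}+\beta_{j+1},
$$
so they lie in that open set. By (ii) and the choice of $\beta_0$ they have $\dist(X',\K)<\rho-2\beta_{j+1}$. By (i) they belong to $\U_{j+1}$. Thus (R) holds with $r_j=r_*$.

For each $g\in(0,1)$ apply Lemma \ref{l:iteration} to $u_*=0$ and $W_*=T_F(0)-(0,gI)$. We get a stationary map $u$ which vanishes on $\partial\Omega$, has $|Du|\le R$ and $\mathbb E(u)=(F(0)+g)|\Omega|$, and is nowhere $C^1$.

Finally let $s=\eps/(R+1)$, $\tilde F(X)=F((X-I)/s)$ and $\tilde u=x+su$. If $T_F(Du)=(Y,Z)$, then $T_{\tilde F}(D\tilde u)=(Y/s,\,Z+Y/s)$. Hence $\tilde u$ is stationary for $\tilde F$. Extended by zero, $su$ is a contraction of $\R^2$. So $\tilde u$ is a bi-Lipschitz homeomorphism of $\R^2$ which fixes every point outside $\Omega$.\qed

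\section{The twelve cones}\label{s:cones}

\subsection{Stresses carried by a cone}
By a \emph{reflection} we mean an orthogonal matrix of determinant $-1$. Let
$$
H(X)=\{W:\gamma(X,W)=0\},
$$
a space of dimension $7$. If $X-A$ has rank one and $t$ spans its kernel, set
$$
V(A,X)=\{(b\otimes t,\ A^Tb\otimes t):b\in\R^2\}\subset H(X).
$$
From $X^T\cof X=(\det X)I$ we obtain
\begin{equation}\label{e:wall}
T_{-q_k}(X)=-\bigl(\cof(X-A_k),\ A_k^T\cof(X-A_k)\bigr).
\end{equation}
Since $\cof(a\otimes n)=a^\perp\otimes n^\perp$, the space $V(A_k,X)$ consists of the stresses \eqref{e:wall} at the points $A_k+a\otimes n$, where $n\perp t$.

\begin{lemma}\label{l:three}
Let $X\in\M$, let $Q$ be a reflection and $s\ne0$. For unit vectors $n$ put $A(n)=X-sQn\otimes n$. If $n_1,n_2,n_3$ are pairwise non-parallel, the sum of the three spaces $V(A(n_i),X)$ is the six-dimensional space
$$
\{(Y,Z):\ Z-X^TY\text{ is trace-free},\ \ sQ^TY+Z-X^TY\text{ is symmetric}\}.
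$$
This space contains $V(A(n),X)$ for every $n$.
\end{lemma}

\begin{proof}
The map $(Y,Z)\mapsto(Z-X^TY,\ sQ^TY+Z-X^TY)$ is a linear isomorphism. Let $t=n^\perp$. The element of $V(A(n),X)$ with $b=Q(\alpha n+\alpha't)$ is sent to
$$
(-s\alpha\,n\otimes t,\ s\alpha'\,t\otimes t).
$$
The three matrices $t_i\otimes t_i$ form a basis of the symmetric matrices. Hence the matrices $n_i\otimes t_i=-J(t_i\otimes t_i)$ form a basis of the trace-free ones.
\end{proof}

\subsection{Choice of the apexes}
Let $Q_0=\operatorname{diag}(1,-1)$. Take pairwise non-parallel unit vectors $n_1,\dots,n_4$ and set
$$
P_i=-s_iQ_0n_i\otimes n_i,\qquad s_1=s_2=s_3=1,\quad s_4=2.
$$
Then $\det(P_i-P_j)=s_is_j(n_i^\perp\cdot n_j)^2>0$ for $i\ne j$. Moreover
\begin{equation}\label{e:span}
V(P_1,0)+\dots+V(P_4,0)=H(0).
\end{equation}
Indeed, by Lemma \ref{l:three} the first three spaces span a six-dimensional space on which $Q_0Y+Z$ is symmetric. The fourth contains $(Q_0n_4\otimes n_4^\perp,\,-2n_4\otimes n_4^\perp)$, for which it is not.

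On $SO(2)$, the function $f_i(\Theta)=\cof P_i:\Theta$ is a linear combination of the sine and cosine of the angle. It is not identically zero, since a matrix of rank one is not a multiple of a reflection. Let $\Theta_i^0$ be a zero of $f_i$; it is a simple zero. Let $\Theta_i^1,\Theta_i^2,\Theta_i^3$ be distinct rotations at which $f_i>0$. Put
$$
O_i=P_i-r\Theta_i^0,\qquad\B_i=B_{5r}(O_i).
$$
We fix $r>0$ so small that $\det(X-X')>0$ whenever $X\in\overline\B_i$, $X'\in\overline\B_j$ and $i\ne j$. The \emph{apexes} $A_1,\dots,A_{12}$ are the matrices
$$
O_i+r\Theta_i^l\in\B_i,\qquad1\le i\le4,\quad1\le l\le3.
$$
For such an apex,
$$
q_k(0)=\det\bigl(P_i+r(\Theta_i^l-\Theta_i^0)\bigr)=rf_i(\Theta_i^l)+r^2\det(\Theta_i^l-\Theta_i^0)>0.
$$
So $0$ belongs to the open set $\mathcal O=\{\min_kq_k>0\}$.

A \emph{centre} is a matrix $X^*=O_i+rQ$, where $Q$ is a reflection. Every rotation can be written as $Q-2Qn\otimes n$ with $|n|=1$, and distinct rotations give non-parallel vectors $n$. Thus every point of the circle $O_i+rSO(2)$, and in particular each of the three apexes in $\B_i$, has the form
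\begin{equation}\label{e:centre}
X^*-2rQn\otimes n.
\end{equation}
The \emph{contacts} of $X^*$ with an apex $A_k$ of the form \eqref{e:centre} are the four matrices
\begin{equation}\label{e:contact}
A_k+a\otimes n,\qquad a=r_0(\pm Qn\pm Qn^\perp).
\end{equation}
Distinct apexes have $\det(A_k-A_l)>0$. We can therefore fix $r_0\in(0,r)$ so small that $q_l>0$ at the points \eqref{e:contact} for all $l\ne k$. Centres and contacts form a compact set on which all $q_k\ge0$. Each of them lies within distance $3r$ of the corresponding $O_i$.

\subsection{Decomposition of a defect}

\begin{definition}
Let $D\in H(X)$. A \emph{tree} for $(X,D)$ is a finite rooted tree whose nodes $v$ carry labels $(X_v,W_v)$ with $W_v\in H(X_v)$. The root has the label $(X,D)$, and we require:
\begin{enumerate}[(a)]
\item if $w$ is a child of $v$, then $X_w-X_v=a\otimes n$ and $W_w=(b\otimes n^\perp,z\otimes n^\perp)$ for some $a,b,z$ and a unit vector $n$;
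\item if $v$ is not a leaf, then $W_v$ is the sum of the $W_w$ over its children;
\item $\min_kq_k(X_v)\ge0$ if $v$ is not the root;
\item if $w$ is a leaf with parent $v$, then $X_v$ is a centre, $X_w$ is a contact of $X_v$ with an apex $A_k$, and $W_w=c_wT_{-q_k}(X_w)$ with $c_w\ge0$;
\item each of the balls $\B_i$ contains $X_w$ for some leaf $w$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:trees}
There are a compact set $\K\ni0$, $\rho\in(0,\frac12)$ with $B_\rho\subset\mathcal O$, and $N\in\mathbb N$ with the following property. If $\dist(X,\K)<\rho$ and $D\in H(X)$, then $(X,D)$ has a tree with at most $N$ nodes. In this tree $X_v\in\K$ at all nodes other than the root, and all $|W_v|$ and $c_w$ are at most $N|D|$.
\end{lemma}

\begin{proof}
{\bf 1. Matrices near $0$.} The equation $\det(O_i+r\Theta-X)=0$ holds at $X=0$, $\Theta=\Theta_i^0$. Its derivative in $\Theta$ there is $rf_i'(\Theta_i^0)\ne0$. So for $X$ near $0$ it has a solution $\Theta_i(X)$ which depends continuously on $X$. Let $P_i(X)=O_i+r\Theta_i(X)$, and let $t_i$ span the kernel of the rank-one matrix $X-P_i(X)$. By \eqref{e:span} and continuity, for $X$ in a small ball we can write every $D\in H(X)$ as
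$$
D=D_1+\dots+D_4,\qquad D_i\in V(P_i(X),X),\qquad|D_i|\le C|D|.
$$
Let $Q_i$ be the reflection with $Q_it_i=\Theta_i(X)t_i$, and consider the centre $X_i^*=O_i+rQ_i$. Then $X_i^*t_i=P_i(X)t_i=Xt_i$. Hence $(X_i^*,D_i)$ satisfies (a) as a child of the root, and $D_i\in V(P_i(X),X_i^*)$.

By \eqref{e:centre} and Lemma \ref{l:three}, $D_i$ is a sum of elements of the spaces $V(A_k,X_i^*)$, where $A_k$ runs through the three apexes in $\B_i$. Each of these elements is a nonnegative combination of the stresses \eqref{e:wall} at the four contacts \eqref{e:contact}. The coefficients can be bounded by $C|D|$, since the set of reflections is compact. We attach all twelve contacts of $X_i^*$ as leaves, including those with coefficient zero. This gives a tree.

{\bf 2. Chains.} A \emph{chain} for $X^0$ is a sequence $X^0,X^1,\dots,X^m=0$ such that $X^1,\dots,X^m\in\mathcal O$ and each $X^i-X^{i+1}$ has rank one. Given a chain, let $\Delta_m\subset\mathcal O$ be a closed ball around $0$ on which Step 1 applies. Going backwards, choose closed balls $\Delta_i$ around $X^i$, contained in $\mathcal O$ for $i\ge1$, and matrices $a\otimes n^l$, $l=1,2,3$, close to $X^i-X^{i+1}$. We require that the unit vectors $n^l$ are pairwise non-parallel and that
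$$
\Delta_i-a\otimes n^l\subset\tfrac12\Delta_{i+1},
$$
where $\frac12\Delta$ is the concentric ball of half the radius.

Let $X\in\Delta_i$ and $t^l=(n^l)^\perp$. The stresses
$$
\bigl(b\otimes t^l,\ X^Tb\otimes t^l+\alpha\,n^l\otimes t^l\bigr),\qquad b\in\R^2,\ \alpha\in\R,\ l=1,2,3,
$$
span $H(X)$, because $b\otimes t^l$ span all matrices and $n^l\otimes t^l$ span the trace-free ones. Such a stress also belongs to $H(X-a\otimes n^l)$. So we can decompose $D\in H(X)$ into three such stresses of size at most $C|D|$, and give the root three children at the points $X-a\otimes n^l$. By backward induction, trees with uniform bounds exist for all $X\in\Delta_i$. Their nodes other than the root are centres, contacts, or points of the balls $\frac12\Delta_j$, $j>i$.

{\bf 3. Every centre and every contact has a chain.} Let $\mathcal O_0$ be the component of $\mathcal O$ containing $0$. Every point of $\mathcal O_0$ has a chain: join it to $0$ by short steps, and write each step as a sum of at most two short matrices of rank one.

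Call a matrix conformal if it is a multiple of a rotation. Let $\Sigma_i$ be the set of points $O_i+K\in\B_i$ with $K$ conformal, with the three apexes removed. Then $\Sigma_i$ is connected, lies in $\mathcal O$, and contains $P_i$. Each $q_k$ is affine on the rank-one segment $[0,P_i]$ and positive at its ends. Hence $\Sigma_i\subset\mathcal O_0$.

A centre or contact $X^0\in\B_i$ differs from an apex by a matrix of rank one. So $X^0=O_i+K+sQ$, with $K$ conformal, $Q$ a reflection and $s>0$. For any rotation $\Theta$, the matrix $X^1=O_i+K+s\Theta$ differs from $X^0$ by a matrix of rank one, and
$$
|X^1-O_i|\le\sqrt2\,|X^0-O_i|<5r.
$$
For all but at most three $\Theta$ we have $X^1\in\Sigma_i$. Thus $X^0$ has a chain.

{\bf 4. Conclusion.} Cover the compact set of centres and contacts by finitely many of the balls $\frac12\Delta_0$. Let $\K$ be the union of all the balls $\frac12\Delta_i$ in the corresponding chains. Take $\rho<\frac12$ less than half the smallest radius of the $\Delta_i$. Then every $X$ with $\dist(X,\K)<\rho$ lies in one of the balls $\Delta_i$, and Step 2 applies.
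\end{proof}

\section{From trees to laminates}\label{s:laminates}

We now prove Proposition \ref{p:step}. Take $A_k$, $\K$, $\rho$ and $N$ from Section \ref{s:cones}, and choose $R$ with $\K+B_1\subset B_R$. Let $r_*$ be half the least distance between two of the balls $\B_i$. In this section the constants $C$, and those implicit in $O(\cdot)$, depend only on these data. In particular they do not depend on $c$, which we take small in terms of them. We set
$$
\kappa=M\eta^{-N-1},\qquad G=G_{\delta,\eta},
$$
and record that
\begin{equation}\label{e:relations}
M\eta=c,\qquad\eta\le c^2\beta\le c^2\delta,\qquad\max(g,\ \delta Mg)\le\frac g\beta=c\vartheta Mg.
\end{equation}

{\bf Step 1: Masses.} The stress $D^0=D+(0,gI)$ lies in $H(X)$, and $|D^0|\le2Mg$. Take the tree for $(X,D^0)$ given by Lemma \ref{l:trees}. Add one more leaf $*$, with the same parent and the same matrix as some existing leaf, and with $W_*=0$. Its purpose is to use up the gap. Let $N'\le N+1$ be the number of nodes.

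Give the root the mass $1$, and give a node of depth $d\ge1$ which is not a leaf the mass $m_v=\eta^dg$. For the leaves put
$$
m_w=\frac{c_w+g}\kappa\quad(w\ne*),\qquad m_*=\frac{7g}{8\kappa\beta}.
$$
Every leaf has $g/\kappa\le m_w\le CMg/\kappa=C\eta^{N+1}g$. Therefore, if $w$ is a child of $v$,
\begin{equation}\label{e:masses}
g/\kappa\le m_w\le C\eta\min(m_v,g).
\end{equation}
In particular the children of $v$ have total mass at most $m_v/2$.

{\bf Step 2: The gradients.} We first carry out the splittings in the variable $X$ only. Start with the point $X$, of mass $1$, at the root. At a node $v$ we split off its children one at a time. If the current point at $v$ is $X^\circ$, of mass $\mu$, then the child $w$ receives the point
$$
\tilde X_w=X^\circ+\Xi_w
$$
with mass $m_w$. The current point becomes $X^\circ-m_w\Xi_w/(\mu-m_w)$, of mass $\mu-m_w$. What remains at $v$ in the end is an atom $X_v'$ of mass $m_v'\in[m_v/2,m_v]$. For a leaf, $X_w'=\tilde X_w$ and $m_w'=m_w$.

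If $w$ is not a leaf, take $\Xi_w=X_w-X_v$. If $w$ is a leaf, we tilt this direction slightly. By \eqref{e:centre} and \eqref{e:contact},
$$
X_v=A_k+a_0\otimes n,\qquad X_w=A_k+a\otimes n,\qquad|a^\perp\cdot a_0|=2rr_0.
$$
We take
$$
\Xi_w=(a-a_0)\otimes n',\qquad n'=n+\theta n^\perp.
$$
As long as the $\Xi_w$ are bounded, \eqref{e:masses} shows inductively that the current point at $v$ is always $X_v+O(\eta)$. So $q_k(X^\circ+\Xi_w)$ is an affine function of $\theta$, with value $O(\eta)$ at $\theta=0$ and slope $-a^\perp\cdot a_0+O(\eta)$. Hence there is $\theta=O(\delta)$ with
$$
q_k(X_w')=-\delta-y_w,\qquad\text{where $y_w=\eta$ for $w\ne*$, and $y_*=\beta$.}
$$
In particular $\Xi_w$ is bounded, which closes the induction.

At a leaf we have $X_w'=X_w+O(\delta)$, so that $q_l(X_w')>0$ for $l\ne k$. Since $y_w\ge\eta$, \eqref{e:G} gives
\begin{equation}\label{e:leaf}
y_w-\eta\le G(X_w')\le y_w,\qquad T_G(X_w')=T_{-q_k}(X_w)+O(\delta).
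\end{equation}
At the root, $X_v'=X+O(\eta g)$. At the remaining nodes, $X_v'=X_v+O(\eta)$. By (c), the assumption on $q_k(X)$ and \eqref{e:relations}, all $q_k>-\delta$ at $X$ and at every atom which is not a leaf. So $G$ vanishes near these points. This proves (ii) and $X'\in B_R$. Property (iv) follows from (e).

{\bf Step 3: The gaps.} Since $F(X)=F_0(X)$ and $\|F_0\|_{C^2}\le1$, \eqref{e:masses} gives
$$
\sum_vm_v'F(X_v')-F(X)=O(\eta g)+\kappa\sum_{w\text{ leaf}}m_wG(X_w').
$$
By \eqref{e:leaf}, the leaves other than $*$ contribute at most $CMg\eta=Ccg$. The leaf $*$ contributes between $\frac78(1-c^2)g$ and $\frac78g$. Hence, for small $c$,
$$
\bar g:=\gamma(X,W)-\sum_vm_v'F(X_v')\in\Bigl(\frac g{16},\frac{3g}{16}\Bigr).
$$
We share this remainder equally among the atoms, by prescribing the gaps
$$
g_v'=\frac{\bar g}{N'm_v'}.
$$
Then $\sum m_v'g_v'<g/4$. Also $0<g_v'<\kappa$, because $m_v'\ge g/(2\kappa)$.

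Let $\Gamma_w$ be the sum of $m_v'(F(X_v')+g_v')$ over $w$ and its descendants. At the root this sum is $\gamma(X,W)$. At every other node $|\Gamma_w|\le Cg$.

{\bf Step 4: The stresses.} We repeat the splittings of Step 2 for states, starting from $(X,W)$. Let $(X^\circ,W^\circ)$ be the current state at $v$, of mass $\mu$, and let $w$ be the next child. Write $W_w=(b\otimes n^\perp,z\otimes n^\perp)$ as in (a). Let $n'$ be as in Step 2 if $w$ is a leaf, and $n'=n$ otherwise. Put $t'=(n')^\perp$. The child receives the state $(\tilde X_w,S_w/m_w)$, where
$$
S_w=m_wW^\circ+\bigl(b\otimes t',\ (z+\tau_wt')\otimes t'\bigr).
$$
This state differs from the current one by an element of $\Lambda$. The new current state is determined by the barycenter. We choose $\tau_w\in\R$ so that
\begin{equation}\label{e:tau}
\gamma(\tilde X_w,S_w)=\Gamma_w.
\end{equation}
This is possible because $\tau_w$ enters the left-hand side with the coefficient $-|t'|^2/2$.

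We obtain a laminate of finite order $\nu=\sum m_v'\delta_{(X_v',W_v')}$ with barycenter $(X,W)$. Since $\gamma$ is affine along $\Lambda$, its integral is preserved by each splitting. By \eqref{e:tau}, the atom at $v$ therefore has exactly the prescribed gap $g_v'$.

We claim that
\begin{equation}\label{e:S}
S_w=W_w+O(g/\beta)
\end{equation}
for every node other than the root. We argue by induction, in the order of the splittings. If $v$ is not the root, $\mu W^\circ$ equals $S_v$ minus the $S_{w'}$ of the earlier children. Then $|\mu W^\circ|\le CMg$. If $v$ is the root, the same identity with $W$ in place of $S_v$ gives $|W^\circ|\le CM$. In both cases \eqref{e:masses} yields
$$
|m_wW^\circ|\le C\eta Mg\le Cg.
$$
Next, $t'=n^\perp+O(\delta)$, $\tilde X_w=X_w+O(\delta)$, $|W_w|\le CMg$ and $\gamma(X_w,W_w)=0$. Together with $|\Gamma_w|\le Cg$, \eqref{e:tau} now gives $|\tau_w|\le C(g+\delta Mg)$. By \eqref{e:relations} this proves \eqref{e:S}.

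{\bf Step 5: The defects.} We show that every atom satisfies
\begin{equation}\label{e:defect}
m_v'|D_v'|\le Cg/\beta.
\end{equation}

If $v$ is a leaf, then $m_v'W_v'=W_v+O(g/\beta)$ by \eqref{e:S}. By \eqref{e:leaf}, (d) and the choice of $m_v$,
$$
m_v'T_F(X_v')=O(m_v)+\kappa m_v\bigl(T_{-q_k}(X_v)+O(\delta)\bigr)=W_v+O(g/\beta).
$$

If $v$ is neither a leaf nor the root, then (b) and \eqref{e:S} give
$$
m_v'W_v'=S_v-\sum_{w\text{ child}}S_w=O(g/\beta).
$$
Moreover $m_v'T_F(X_v')=m_v'T_{F_0}(X_v')=O(\eta g)$.

If $v$ is the root, then
$$
m_v'W_v'=W-D^0+O(g/\beta)=T_{F_0}(X)+O(g/\beta).
$$
Here $m_v'T_F(X_v')=T_{F_0}(X)+O(\eta g)$, since $m_v'=1-O(\eta g)$, $X_v'=X+O(\eta g)$ and $T_{F_0}$ is Lipschitz.

This proves \eqref{e:defect}. As $m_v'g_v'\ge g/(16N')$, we conclude that
$$
|D_v'|\le\frac C\beta\,g_v'=Cc\,\vartheta Mg_v'<\vartheta Mg_v'
$$
for small $c$. This completes (i).

It remains to check the second estimate in (iii). The atoms other than the root have total mass $O(\eta g)$, and the root moves by $O(\eta g)$. So $\int|X'-X|\,d\nu\le Cg$, and Step 3 gives $\int|F(X')-F(X)|\,d\nu\le Cg$. Finally $|S_w|\le CMg$ for all $w$ and $|W|\le CM$, whence $\int|W'-W|\,d\nu\le CMg$. Proposition \ref{p:step} is proved.\qed

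\end{document}
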